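\documentclass[10pt]{article}
\usepackage[hmargin=3.5cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wh}{\widehat}

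\begin{document}

\title{\bf Poisson suspensions of zero entropy \\ that are isomorphic to Gaussian automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the classes of Gaussian automorphisms and of ergodic Poisson suspensions meet in zero entropy. Our first result is an ergodic, infinite measure preserving transformation whose Poisson suspension is isomorphic to the shift of a real stationary Gaussian sequence with singular spectral measure. Our second result is such a transformation whose Poisson suspension is isomorphic to the Gaussian automorphism built on its own Koopman operator. The systems we obtain are weakly mixing and rigid, and each construction yields a continuum of pairwise disjoint examples.
\end{abstract}

\section{Introduction}

\subsection{Gaussian systems and Poisson suspensions}

Probability theory supplies ergodic theory with two basic constructions. An orthogonal operator $U$ acts on the Gaussian process indexed by its Hilbert space, which gives the \emph{Gaussian automorphism} $G(U)$. When $U$ has a cyclic vector, $G(U)$ is the shift of a real stationary Gaussian sequence. A transformation $T$ that preserves an infinite measure moves the points of the Poisson process with that intensity, which gives the \emph{Poisson suspension} $T_*$. The two constructions correspond to the two parts of a stationary infinitely divisible process \cite{Mar1970,Roy2007}.

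Spectral theory does not separate them. If $\wh T$ is the Koopman operator of $T$, then the Koopman operators of $T_*$ and of $G(\wh T)$ are both equivalent to the second quantization of $\wh T$. The systems themselves can also coincide. For instance, when $T$ is the unit translation of the line, both are Bernoulli shifts of infinite entropy, and any two such shifts are isomorphic \cite{Orn1970}. In zero entropy, on the other hand, the known comparison theorems say that certain Gaussian automorphisms and certain Poisson suspensions are disjoint. They leave a basic problem open.
\begin{quote}
\emph{Can a non-trivial ergodic Poisson suspension of zero entropy be isomorphic to a Gaussian automorphism?}
\end{quote}

We show that it can, under both natural readings of the problem. In Theorem \ref{thm:scalar} the Gaussian automorphism is the shift of a single real sequence. In Theorem \ref{thm:koopman} it is $G(\wh T)$, the spectral twin of $T_*$. Theorem \ref{thm:many} provides a continuum of pairwise disjoint examples of each kind.

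The proof exploits conditional Gaussianity. If the points of a Poisson process carry independent Gaussian marks, then the marks form a Gaussian family that is independent of the positions. This family is not invariant under the dynamics, because the motion of the positions permutes the labels of the marks. We show that an orthogonal change of coordinates, depending on the positions, removes the permutations when the marks decorrelate much faster than the positions move, along a sequence of time scales. The suspension then splits into a Gaussian factor and the suspension formed by the positions. Next, we encode the positions themselves as rare values of new Gaussian marks, carried by a much denser Poisson process, and repeat. After infinitely many steps only the Gaussian factors remain.

\subsection{Related literature}

The classical theory of both constructions is presented in the monograph of Cornfeld, Fomin, and Sinai \cite{CFS1982}. The Fock space description in the Poisson case goes back to It\^o \cite{Ito1956}. Joinings of Gaussian automorphisms were studied by Lema\'nczyk, Parreau, and Thouvenot \cite{LPT2000}, and joinings of Poisson suspensions by Derriennic, Fr\k{a}czek, Lema\'nczyk, and Parreau \cite{DFLP2008} and by Roy \cite{Roy2007,Roy2009}.

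The closest earlier work compares the two classes directly. Roy \cite{Roy2009} showed that Gaussian automorphisms whose spectral measure has the Foia\c{s}--Str\u{a}til\u{a} property are disjoint from ergodic Poisson suspensions. Parreau and Roy \cite{PR2015} constructed prime Poisson suspensions, which cannot be Gaussian. Janvresse, Roy, and de la Rue \cite{JRR2017} found a class of transformations whose suspensions are disjoint from the shifts of all real stationary Gaussian sequences. We know of no earlier example in the opposite direction, even of an ergodic Poisson suspension having a non-trivial Gaussian factor of zero entropy.

Two classical ideas enter our argument. The change of coordinates is a limit of the operators in Fell's absorption principle for the regular representation (\cite{Fell1962}, see also \cite[Appendix E]{BHV2008}). The transformation $T$ is a limit of elements of larger and larger tori, in the spirit of the approximation method of Anosov and Katok \cite{AK1970}. Our base space can also be viewed as a variant of the restricted infinite products studied by Hill \cite{Hill1971}. All steps are proved below, apart from textbook facts on Gaussian and Poisson processes \cite{Jan1997,LP2017}, on spectra \cite{CFS1982}, and on Polish spaces \cite{Kec1995}.

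\section{Definitions and main results}

\subsection{Notation}

We write $\N=\{1,2,\ldots\}$, $\T=\R/\Z$, and $\ell^2=\ell^2(\N)$. The half-line $\R_+$ always carries Lebesgue measure. Measure spaces are standard and $\sigma$-finite, and null sets are ignored. Hilbert spaces are real and separable, and we reorder tensor factors without comment. The orthogonal group $O(\cK)$ of a Hilbert space $\cK$ is a Polish group in the strong operator topology. On each Polish space we fix a complete compatible metric, denoted by $d$.

The group of invertible measure preserving transformations of $X$ is $\Aut(X)$. The \emph{Koopman operator} of $S\in\Aut(X)$ is $\wh Sf=f\circ S^{-1}$. We give $\Aut(X)$ the usual Polish topology, in which $S_n\to S$ means that $\wh S_n\to\wh S$ strongly on $L^2(X)$. The convergence then also holds strongly on $L^1(X)$. We call $S$ \emph{rigid} if $S^{n_k}\to\id$ for some $n_k\to\infty$. Two probability preserving transformations are \emph{disjoint} if their only joining is the product measure.

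\subsection{Definition of the two systems}

An \emph{isonormal process} on a Hilbert space $H$ is a linear map $W$ from $H$ to random variables such that $W(h)\sim N(0,\|h\|^2)$. Let $\Omega_H$ be a probability space whose $\sigma$-algebra is generated by such a process. For $U\in O(H)$, the Gaussian automorphism $G(U)\in\Aut(\Omega_H)$ is determined by
\[
\wh{G(U)}\,W(h)=W(Uh),\quad h\in H.
\]
Thus, a probability preserving transformation $Q$ is isomorphic to $G(U)$ precisely when its $\sigma$-algebra is generated by an isonormal process $Z$ on $H$ with $\wh QZ(h)=Z(Uh)$. The same criterion, with a single process $Z$, applies to group actions. We write $G_\sigma$ for the shift of the real centered stationary Gaussian sequence with spectral measure $\sigma$.

For a non-atomic measure space $X$, let $X^*$ be the probability space of the Poisson process $N$ whose intensity is the measure of $X$. For $S\in\Aut(X)$, the Poisson suspension $S_*\in\Aut(X^*)$ applies $S$ to every point of the configuration.

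The maps $U\mapsto G(U)$ and $S\mapsto S_*$ are continuous homomorphisms. The operator $\wh{G(U)}$ is the direct sum of the symmetric tensor powers of $U$, and $\wh{S_*}$ is likewise the direct sum of those of $\wh S$. Consequently, in the weak operator topology,
\begin{equation}\label{eq:fock}
U_n\to0\ \Longrightarrow\ \wh{G(U_n)}\to\E,\qquad
\wh S_n\to0\ \Longrightarrow\ \wh{(S_n)_*}\to\E,
\end{equation}
where $\E$ is the projection onto the constants.

\subsection{Isomorphism theorems}

The following theorems are proved in Section \ref{sec:proofs}, after preparations in Sections \ref{sec:marks} and \ref{sec:construction}.

\begin{thm}[Real Gaussian sequence]\label{thm:scalar}
There exist an ergodic, rigid $T\in\Aut(\R_+)$ and a continuous singular measure $\sigma$ on $\T$ such that $T_*$ is isomorphic to $G_\sigma$. In particular, the common system is weakly mixing and has zero entropy.
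\end{thm}

In probabilistic terms, there is a functional $\xi$ of the Poisson process such that the sequence $(\xi\circ T_*^n)_{n\in\Z}$ is exactly Gaussian, has singular spectrum, and determines the Poisson process almost surely.

\begin{thm}[Spectral twin]\label{thm:koopman}
There exists an ergodic, rigid $T\in\Aut(\R_+)$ such that $T_*$ is isomorphic to $G(\wh T)$. The common system is weakly mixing and has singular spectrum and zero entropy.
\end{thm}

\begin{thm}[Many examples]\label{thm:many}
In each of Theorems \ref{thm:scalar} and \ref{thm:koopman}, there is a continuum of transformations $T$ with the stated properties whose suspensions are pairwise disjoint.
\end{thm}

\subsection{Some comments on the results}

\subsubsection{Isomorphism invariants}

Poisson suspensions with few factors or few joinings can be told apart from Gaussian systems, as in \cite{PR2015,JRR2017}. By Theorem \ref{thm:scalar}, no isomorphism invariant separates the two classes in general, even among rigid, weakly mixing systems. Our examples are far from those in the cited papers, since each of them is isomorphic to its own infinite Cartesian power (Lemma \ref{lem:gaussian}).

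\subsubsection{The mixing case}

Rigidity is essential to our method, as it provides the time scales along which the positions are almost frozen. We do not know whether a \emph{mixing} Poisson suspension of zero entropy can be Gaussian. Also, Theorems \ref{thm:scalar} and \ref{thm:koopman} come from two variants of one construction, and we do not claim that the same $T$ serves for both.

\section{Gaussian marks}\label{sec:marks}

This section describes the Gaussian families contained in a marked Poisson process. We then show that any Poisson process is approximately a function of such a family.

\subsection{Conditionally Gaussian families}

Let $W$ be an isonormal process on $\cL$ that is independent of a $\sigma$-algebra $\cB$. The formula $\W(\phi\otimes h)=\phi\,W(h)$ extends to a linear isometry $\W$ from $L^2(\cB;\cL)=L^2(\cB)\otimes\cL$ to the square integrable random variables. Given $\cB$, the variable $\W(\xi)$ is centered Gaussian with variance $\|\xi\|_\cL^2$.

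A \emph{frame} is an orthogonal isomorphism $\Psi:L^2(\cB;\cL')\to L^2(\cB;\cL)$ that commutes with multiplication by $L^\infty(\cB)$. Given a frame, we put
\[
W^\Psi(h)=\W\big(\Psi(1\otimes h)\big),\quad h\in\cL'.
\]

\begin{lem}[Change of frame]\label{lem:frame}
Let $\Psi$ be a frame.
\begin{enumerate}[label=(\arabic*)]
\item The process $W^\Psi$ is isonormal and independent of $\cB$, and $\cB\vee\sigma(W^\Psi)=\cB\vee\sigma(W)$.
\item Let $Q$ be an automorphism of the underlying probability space that leaves $\cB$ invariant. If $\wh Q\,\W=\W A$ and $A\Psi=\Psi(\wh Q\otimes U)$ for some orthogonal operators $A$ and $U$, then $\wh QW^\Psi(h)=W^\Psi(Uh)$ for all $h\in\cL'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\phi\in L^\infty(\cB)$ we have
\[
\E\big[\phi^2\|\Psi(1\otimes h)\|_\cL^2\big]=\|\Psi(\phi\otimes h)\|^2=\E[\phi^2]\,\|h\|^2,
\]
so $\|\Psi(1\otimes h)\|_\cL=\|h\|$ almost surely. The conditional law of $W^\Psi(h)$ given $\cB$ is therefore $N(0,\|h\|^2)$. Since $W^\Psi$ is linear, it is isonormal and independent of $\cB$. The variables $\phi\,W^\Psi(h)=\W(\Psi(\phi\otimes h))$ span a dense subspace of the range of $\W$, and this range contains all values of $W$. Hence $\sigma(W)\subset\cB\vee\sigma(W^\Psi)$. The inclusion $\sigma(W^\Psi)\subset\cB\vee\sigma(W)$ is clear.

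(2) As $\wh Q1=1$, we have $\wh QW^\Psi(h)=\W(A\Psi(1\otimes h))=\W(\Psi(1\otimes Uh))$.
\end{proof}

\subsection{Marked Poisson processes}\label{subs:marked}

Let $M=\Omega_H$, where $H\neq\{0\}$, with probability measure $\gamma$ and isonormal process $W_H$. Let $Y=\R_+$. The Poisson process on $M\times Y$ consists of points $(m_n,y_n)$ with $y_1<y_2<\cdots$. By the marking theorem, the positions $\omega=\{y_n\}$ form a Poisson process on $Y$, and the \emph{marks} $m_1,m_2,\ldots$ are independent with law $\gamma$ and independent of $\omega$. Thus,
\begin{equation}\label{eq:markprocess}
W(a\otimes h)=\sum_{n}a_nW_H(h)(m_n),\quad a\in\ell^2,\ h\in H,
\end{equation}
defines an isonormal process on $\ell^2\otimes H$. It is independent of $\cB=\sigma(\omega)$ and generates the same $\sigma$-algebra as the marks. The associated isometry $\W$ is defined on $\cM\otimes H$, where
\[
\cM=L^2(Y^*;\ell^2).
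\]

We may view $\xi\in\cM$ as a function of pairs $(\omega,y)$ with $y\in\omega$, through $\xi(\omega,y_n)=\xi_n(\omega)$. An element $S\in\Aut(Y)$ acts on $\cM$ in two ways:
\[
\big(V(S)\xi\big)(\omega,y)=\xi(S_*^{-1}\omega,S^{-1}y),\qquad V^\circ(S)=\wh{S_*}\otimes I_{\ell^2}.
\]
The first operator follows the points, whereas the second keeps their labels fixed.

\begin{lem}[Relabeling]\label{lem:relabel}
The maps $V,V^\circ:\Aut(Y)\to O(\cM)$ are continuous homomorphisms, and $V(S)V^\circ(S)^{-1}$ commutes with multiplication by $L^\infty(Y^*)$. If $U\in O(H)$ and $Q=(G(U)\times S)_*$, then
\begin{equation}\label{eq:covariance}
\wh Q\,\W=\W\big(V(S)\otimes U\big).
\end{equation}
\end{lem}

\begin{proof}
By the Mecke formula \cite[Theorem 4.1]{LP2017}, the map that sends $\xi$ to the function $(\omega,y)\mapsto\xi(\omega\cup\{y\},y)$ is an orthogonal isomorphism from $\cM$ onto $L^2(Y^*\times Y)$. It turns $V(S)$ into $\wh{S_*}\otimes\wh S$, so $V$ is a continuous homomorphism. This is evident for $V^\circ$. For $\phi\in L^\infty(Y^*)$, both operators conjugate multiplication by $\phi$ to multiplication by $\wh{S_*}\phi$, which gives the commutation.

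Finally, write $m_y$ for the mark at $y$. Then $\W(\xi\otimes h)=\sum_{y\in\omega}\xi(\omega,y)W_H(h)(m_y)$. Given $\omega$, this is an orthogonal series, so the order of summation is irrelevant. The transformation $Q^{-1}$ replaces each point $(m_y,y)$ by $(G(U)^{-1}m_y,S^{-1}y)$. Therefore,
\[
\W(\xi\otimes h)\circ Q^{-1}=\sum_{y\in\omega}\xi(S_*^{-1}\omega,S^{-1}y)\,W_H(Uh)(m_y),
\]
which is \eqref{eq:covariance}.
\end{proof}

We call an isomorphism of measure spaces $\R_+\cong M\times\R_+$ a \emph{splitting}. It presents a Poisson process on $\R_+$ as a marked one. A suitable splitting places almost all of the relevant information in the marks.

\begin{lem}[Splitting]\label{lem:split}
Let $b_1,\ldots,b_r\in L^2(\R_+^*)$, $\phi_1,\ldots,\phi_r\in L^1(\R_+)$, and $\delta>0$. There exist $K\in\N$ and a splitting $\R_+\cong M\times\R_+$ such that, for every $k\leqslant r$,
\begin{enumerate}[label=(\arabic*)]
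\item $b_k$ is at $L^2$-distance less than $\delta$ from a function of the marks $m_1,m_2,\ldots$,
\item the function
\[
y\mapsto\int_M\phi_k(m,y)\gamma(\ud m)-K^{-1}\mathbf 1_{[0,K]}(y)\int\phi_k
\]
has $L^1$-norm less than $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose disjoint sets $A_1,\ldots,A_s\subset\R_+$ of finite positive measures $a_1,\ldots,a_s$ with two properties. Each $b_k$ is at $L^2$-distance less than $\delta/2$ from $\beta_k(N(A_1),\ldots,N(A_s))$ for some bounded $\beta_k$. Each $\phi_k$ is at $L^1$-distance less than $\delta/2$ from the span of the indicators $\mathbf 1_{A_j}$.

Let $a=\sum_ja_j$ and $K>a$. Choose disjoint sets $B_j\subset M$ with $\gamma(B_j)=a_j/K$. Non-atomic standard spaces of equal total mass are isomorphic, so some splitting maps each $A_j$ onto $B_j\times[0,K]$. The linear map in (2) has norm at most $2$ on $L^1$ and annihilates each $\mathbf 1_{A_j}$. This proves (2).

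The number $N_K$ of positions in $[0,K]$ is Poisson distributed with mean $K$ and independent of the marks, and $N(A_j)=|\{n\leqslant N_K:m_n\in B_j\}|$. Put $N_j'=|\{n\leqslant K:m_n\in B_j\}|$. The probability that $N(A_j)\neq N_j'$ for some $j$ is at most
\[
\E|N_K-K|\sum_j\gamma(B_j)\leqslant\frac{a}{\sqrt K}.
\]
As the $\beta_k$ are bounded, (1) holds with the functions $\beta_k(N_1',\ldots,N_s')$ once $K$ is large.
\end{proof}

\section{An action of a union of tori}\label{sec:construction}

Embed $\T^l$ in $\T^{l+1}$ by appending a zero coordinate, set $\T^0=\{0\}$, and let $\Gamma=\bigcup_l\T^l$. A \emph{representation} or an \emph{action} of $\Gamma$ is a homomorphism into an orthogonal group or an automorphism group, respectively, that is continuous on each $\T^l$. In this section we construct an action of $\Gamma$ on $\R_+$ whose suspension is Gaussian. The transformation $T$ will later be found in its closure.

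\subsection{Absorption by a regular representation}\label{subs:absorb}

Fix an infinite-dimensional Hilbert space $L$ and a unit vector $e\in L$. For $k\in\N$, let
\[
E_k=\bigotimes_{l\geqslant k}(L,e)
\]
be the infinite tensor product stabilized by $e$. The elementary tensors with all but finitely many entries equal to $e$ span a dense subspace of $E_k$. We write $e_k=e\otimes e\otimes\cdots\in E_k$.

Let $\lambda(t)f=f(\cdot-t)$ on $L^2(\T)$. A \emph{chart} is an orthogonal isomorphism $J:L\to L^2(\T)$. It has \emph{width} $\varepsilon\in(0,1/4]$ if
\[
Je=v_\varepsilon,\quad\text{where}\quad v_\varepsilon=(2\varepsilon)^{-1/2}\mathbf 1_{[-\varepsilon,\varepsilon]}.
\]
For any such $\varepsilon$ and any finite-dimensional $L_0\subset L$, there is a chart of width $\varepsilon$ that maps $L_0$ into $L^2([-\varepsilon,\varepsilon])$, since the latter space is infinite-dimensional.

Charts $J_k,\ldots,J_l$ define a representation $u$ of $\T^l$ on $E_k$. Namely, $u(\bt)$ acts on the factor with index $j\in\{k,\ldots,l\}$ by $J_j^{-1}\lambda(t_j)J_j$ and trivially on the other factors. The coordinates $t_1,\ldots,t_{k-1}$ are ignored. An infinite sequence of charts defines a representation of $\Gamma$ in the same way.

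Let $V$ and $V^\circ$ be continuous representations of $\T^l$ on a Hilbert space $\cK$ that agree on $\T^{k-1}$. Put $C(\bt)=V(\bt)V^\circ(\bt)^{-1}$. Then $C(\bt)$ depends only on $(t_k,\ldots,t_l)$, and
\begin{equation}\label{eq:cocycle}
V(\bt)\,C(\bb-\bt)=C(\bb)\,V^\circ(\bt),\quad \bb,\bt\in\T^l.
\end{equation}
The charts identify $\cK\otimes E_k$ with the space of square integrable functions $f$ of $\bb=(b_k,\ldots,b_l)$ that take values in $\cK\otimes E_{l+1}$. We define the \emph{Fell operator} $\Psi_l\in O(\cK\otimes E_k)$ by
\[
(\Psi_lf)(\bb)=\big(C(\bb)\otimes I\big)f(\bb).
\]
Restricting $V$ and $V^\circ$ to $\T^{l-1}$ and omitting $J_l$ gives an operator $\Psi_{l-1}$ on the same space, with the convention $\Psi_{k-1}=I$.

\begin{lem}[Absorption]\label{lem:absorb}
In this setting, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item We have $(V(\bt)\otimes u(\bt))\Psi_l=\Psi_l(V^\circ(\bt)\otimes u(\bt))$ for all $\bt\in\T^l$. If an operator $A$ on $\cK$ commutes with every $C(\bt)$, then $A\otimes I$ commutes with $\Psi_l$.
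\item Fix $V$, $V^\circ$, $J_k,\ldots,J_{l-1}$, and a neighborhood $\cU$ of $\Psi_{l-1}$. There exist a finite-dimensional $L_0\subset L$ and $\varepsilon_0>0$ such that $\Psi_l\in\cU$ whenever $J_l$ maps $L_0$ into $L^2([-\varepsilon_0,\varepsilon_0])$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $u(\bt)$ translates the variable $\bb$, so the first claim is \eqref{eq:cocycle}. The second is immediate.

(2) Consider a vector $\eta\otimes x$, where $x\in L$ is a unit vector in the factor with index $l$ and $\eta$ belongs to the tensor product of $\cK$ and the remaining factors. Such vectors have dense span, so the strong topology of $O(\cK\otimes E_k)$ is the topology of convergence on them. It thus suffices to make $\|(\Psi_l-\Psi_{l-1})(\eta\otimes x)\|$ small for finitely many of them. Let $L_0$ be spanned by the corresponding vectors $x$.

Regard $\eta$ as a function of $\bb'=(b_k,\ldots,b_{l-1})$. This does not involve $J_l$. If $J_lx$ is supported in $[-\varepsilon_0,\varepsilon_0]$, then
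\begin{align*}
\|(\Psi_l-\Psi_{l-1})(\eta\otimes x)\|^2
&=\iint\big\|\big((C(\bb',s)-C(\bb',0))\otimes I\big)\eta(\bb')\big\|^2(J_lx)(s)^2\,\ud\bb'\,\ud s\\
&\leqslant\sup_{|s|\leqslant\varepsilon_0}\int\big\|\big((C(\bb',s)-C(\bb',0))\otimes I\big)\eta(\bb')\big\|^2\,\ud\bb'.
\end{align*}
The last expression does not depend on $J_l$. It tends to zero with $\varepsilon_0$ by the strong continuity of $C$ and dominated convergence.
\end{proof}

\subsection{The tower of marks}\label{subs:tower}

We treat two cases at once. For $i\in\N$, let
\[
H_i=E_i\quad\text{in Case A},\qquad H_i=\ell^2\otimes\bigoplus_{k\geqslant1}E_i^{\otimes k}\quad\text{in Case B}.
\]
They will lead to Theorems \ref{thm:scalar} and \ref{thm:koopman}, respectively. Each $u\in O(E_i)$ induces an operator $D(u)\in O(H_i)$, acting by tensor powers and trivially on $\ell^2$. In both cases we can write $H_i=E_i\otimes F_i$ and $D(u)=u\otimes F(u)$, where $F$ is a continuous representation of $O(E_i)$ on $F_i$.

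Put $M_i=\Omega_{H_i}$, let $Y_0,Y_1,\ldots$ be copies of $\R_+$, and let $X=Y_0$. The construction depends on the following \emph{data}:
\begin{itemize}
\item a splitting $Y_{i-1}\cong M_i\times Y_i$ for each $i\geqslant1$,
\item a chart $J_{i,l}$, of some width $\varepsilon_{i,l}$, for each $1\leqslant i\leqslant l$.
\end{itemize}
We refer to $i$ as the \emph{level} and to $l$ as the \emph{stage}.

The splittings give $X\cong M_1\times\cdots\times M_i\times Y_i$. Hence the Poisson process on $X$ projects to a Poisson process on each $Y_i$. Let $\cF_i$ be the $\sigma$-algebra of the latter, so that $\cF_0\supset\cF_1\supset\cdots$. Let $W_i$ be the isonormal process \eqref{eq:markprocess} on $\ell^2\otimes H_i$ associated with $Y_{i-1}\cong M_i\times Y_i$. It is independent of $\cF_i$, and $\cF_{i-1}=\sigma(W_i)\vee\cF_i$.

The charts $(J_{i,l})_{l\geqslant i}$ define a representation $u_i$ of $\Gamma$ on $E_i$. We put $D_i=D(u_i)$. For $\bt\in\T^l$, define $S_i(\bt)\in\Aut(Y_i)$ by $S_i(\bt)=\id$ for $i\geqslant l$ and
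\begin{equation}\label{eq:tower}
S_{i-1}(\bt)=G(D_i(\bt))\times S_i(\bt).
\end{equation}
This is consistent, because $D_i$ is trivial on $\T^{i-1}$. Each $S_i$ is an action of $\Gamma$, and we write
\[
R=S_0.
\]
The following observation makes an inductive choice of the data possible. \emph{The restriction of $S_i$ to $\T^l$ involves only the first $l$ splittings and the charts $J_{j,m}$ with $i<j\leqslant m\leqslant l$.}

At each level $i$ we apply Section \ref{subs:absorb}, with the charts $J_{i,l}$, to three pairs of representations.

\emph{First pair.} Take $k=i$, $\cK=\cM=L^2(Y_i^*;\ell^2)$, and the representations $V(S_i(\cdot))$ and $V^\circ(S_i(\cdot))$ of Section \ref{subs:marked}. Denote the Fell operators by $\Psi_{i,l}$. By Lemmas \ref{lem:relabel} and \ref{lem:absorb}, they lie in the closed subgroup $\cO_i\subset O(\cM\otimes E_i)$ of operators that commute with $L^\infty(Y_i^*)$. For any $\Psi\in\cO_i$, the operator $\Psi\otimes I_{F_i}$ is a frame of $L^2(\cF_i;\ell^2\otimes H_i)$. Let $\cG_i(\Psi)$ be the $\sigma$-algebra generated by $W_i^{\Psi\otimes I}$. By Lemma \ref{lem:frame},
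\begin{equation}\label{eq:split}
\cF_{i-1}=\cG_i(\Psi)\vee\cF_i,\quad\text{with $\cG_i(\Psi)$ and $\cF_i$ independent.}
\end{equation}

\emph{Second pair.} Take $k=i$, $\cK=L^2(Y_i)$, $V=\wh S_i$, and the trivial representation as $V^\circ$. Denote the Fell operators by $\Theta_{i,l}$.

\emph{Third pair.} This pair will be used to remove multiplicities. Let $g_{i+1}=G(u_{i+1})$, which is an action on $\Omega=\Omega_{E_{i+1}}$. Write $W$ for the isonormal process of $\Omega$. Let $h_1,h_2\in E_{i+1}$ be the elementary tensors with first entries $J_{i+1,i+1}^{-1}(\sqrt2\cos2\pi\cdot)$ and $J_{i+1,i+1}^{-1}(\sqrt2\sin2\pi\cdot)$ and all other entries equal to $e$. Let $2\pi\chi$ be the polar angle of $(W(h_1),W(h_2))$, so that $\chi:\Omega\to\T$. Since $u_{i+1}(\T^{i+1})$ rotates the plane spanned by $h_1$ and $h_2$,
\begin{equation}\label{eq:angle}
\chi\circ g_{i+1}(\bt)^{-1}=\chi-t_{i+1},\quad\bt\in\T^{i+1}.
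\end{equation}
Write $E_i=L\otimes L\otimes E_{i+2}$ and, accordingly, $u_i=\rho\otimes u_i'$ with $\rho(\bt)=\kappa'(t_i)\otimes\kappa(t_{i+1})$. Here $\kappa'$ and $\kappa$ are the copies of $\lambda$ given by $J_{i,i}$ and $J_{i,i+1}$. Fix an orthogonal isomorphism $P:L\to L\otimes\ell^2$, and define a frame $\Lambda_i:L^2(\Omega;L\otimes L)\to L^2(\Omega;L\otimes L\otimes\ell^2)$ by
\[
(\Lambda_i\xi)(\omega)=\Big(I_L\otimes\big[(\kappa(\chi(\omega))\otimes I_{\ell^2})\,P\,\kappa(-\chi(\omega))\big]\Big)\xi(\omega).
\]
Take $k=i+2$, $\cK=L^2(\Omega;L\otimes L)$, and
\[
V=\Lambda_i^{-1}(\wh g_{i+1}\otimes\rho\otimes I_{\ell^2})\Lambda_i,\qquad V^\circ=\wh g_{i+1}\otimes\rho.
\]
By \eqref{eq:angle}, these representations agree on $\T^{i+1}$, as required. Both conjugate multiplication by $\phi\in L^\infty(\Omega)$ to multiplication by $\wh g_{i+1}\phi$. Hence their Fell operators $\Xi_{i,l}$, $l\geqslant i+2$, commute with $L^\infty(\Omega)$.

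For all three pairs, the spaces on which the Fell operators act do not depend on the data. Moreover, the restrictions of $V$ and $V^\circ$ to $\T^l$ (for $l\geqslant k$) involve only the first $l$ splittings, the charts of earlier stages, and the charts $J_{j,l}$ with $j>i$.

\subsection{Choice of the data}

Let $\bt_{i,l}\in\T^l$ have last coordinate $2\varepsilon_{i,l}$ and all other coordinates zero. Let $\Pi_i$ denote integration over $M_1\times\cdots\times M_i$. On $L^2(X)$, this is the orthogonal projection onto the subspace $L^2(Y_i)$.

\begin{prop}[Construction]\label{prop:construct}
In both Case A and Case B, the data can be chosen with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For each $i$, the operators $\Psi_{i,l}$, $\Theta_{i,l}$, and $\Xi_{i,l}$ converge strongly as $l\to\infty$ to orthogonal operators $\Psi_i$, $\Theta_i$, and $\Xi_i$.
\item We have $\bigvee_i\cG_i(\Psi_i)=\cF_0$.
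\item If $f\in L^\infty(X)$ is a function of the $Y_i$-coordinate for every $i$, then $f$ is constant.
\item The widths are irrational, $\varepsilon_{i,l}\leqslant2^{-l}\varepsilon_{i+1,l}$ for $i<l$, and $d(S_i(\bt_{i,l}),\id)\leqslant2^{-l}$ for $i\leqslant l$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix dense sequences $(\Phi_n)$ in $L^2(X^*)$ and $(\phi_n)$ in $L^1(X)$. At stage $l$ we choose the splitting of $Y_{l-1}$, the charts $J_{1,l},\ldots,J_{l,l}$, and open sets $\cU_{i,l}\subset\cO_i$ with $\Psi_{i,l}\in\cU_{i,l}$ for $i\leqslant l$. We set $\cU_{l,l-1}=\cO_l$ and recall that $\Psi_{l,l-1}=I$. Suppose that the stages before $l$ have been completed.

\emph{Step 1: The splitting.} By \eqref{eq:split}, $\cF_0=\cG'\vee\cF_{l-1}$, where $\cG'=\bigvee_{i<l}\cG_i(\Psi_{i,l-1})$. Each of $\Phi_1,\ldots,\Phi_l$ is therefore at $L^2$-distance less than $2^{-l-1}$ from a finite sum $\sum_ka_kb_k$, with $a_k\in L^\infty(\cG')$ and $b_k\in L^2(\cF_{l-1})$. We apply Lemma \ref{lem:split} on $Y_{l-1}$, with $M=M_l$, to all these $b_k$ and to $\Pi_{l-1}\phi_1,\ldots,\Pi_{l-1}\phi_l$. The new marks generate $\sigma(W_l)=\cG_l(I)$. So, if $\delta$ is small enough, we obtain a splitting $Y_{l-1}\cong M_l\times Y_l$ and a number $K_l$ such that
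\begin{equation}\label{eq:tail}
\Big\|\Pi_l\phi_n-K_l^{-1}\mathbf 1_{[0,K_l]}\int\phi_n\Big\|_{L^1(Y_l)}<2^{-l},\quad n\leqslant l,
\end{equation}
and such that the inequalities
\begin{equation}\label{eq:generate}
\mathrm{dist}\Big(\Phi_n,\,L^2\big(\cG_1(A_1)\vee\cdots\vee\cG_l(A_l)\big)\Big)<2^{-l},\quad n\leqslant l,
\end{equation}
hold for $(A_1,\ldots,A_l)=(\Psi_{1,l-1},\ldots,\Psi_{l,l-1})$.

\emph{Step 2: The neighborhoods.} The set of $(A_1,\ldots,A_l)\in\cO_1\times\cdots\times\cO_l$ satisfying \eqref{eq:generate} is determined by the splittings already chosen, and it is open. Indeed, the distance in \eqref{eq:generate} is the infimum of the distances from $\Phi_n$ to bounded Lipschitz functions of finitely many variables $W_i^{A_i\otimes I}(h)$, and each such variable depends continuously on $A_i$ in $L^2$. We can thus choose open neighborhoods $\cU_{i,l}$ of $\Psi_{i,l-1}$ such that \eqref{eq:generate} holds on $\cU_{1,l}\times\cdots\times\cU_{l,l}$ and
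\[
\overline{\cU_{i,l}}\subset\cU_{i,l-1},\qquad\mathrm{diam}\;\cU_{i,l}<2^{-l}.
\]

\emph{Step 3: The charts.} We choose the charts in the order $J_{l,l},J_{l-1,l},\ldots,J_{1,l}$. When $J_{i,l}$ is to be chosen, the action $S_i$ and the pairs of level $i$ are already defined on $\T^l$. (The third pair is considered only if $l\geqslant i+2$.) Lemma \ref{lem:absorb}(2) gives a finite-dimensional $L_0$ and $\varepsilon_0>0$, which we may take to be common to the three pairs, such that
\[
\Psi_{i,l}\in\cU_{i,l},\qquad d(\Theta_{i,l},\Theta_{i,l-1})<2^{-l},\qquad d(\Xi_{i,l},\Xi_{i,l-1})<2^{-l}
\]
whenever $J_{i,l}$ maps $L_0$ into $L^2([-\varepsilon_0,\varepsilon_0])$. Choose an irrational $\varepsilon_{i,l}<\varepsilon_0\wedge\frac14$ so small that the inequalities in (4) hold. This is possible because $S_i$ is continuous on $\T^l$. Let $J_{i,l}$ be a chart of width $\varepsilon_{i,l}$ that maps $L_0$ into $L^2([-\varepsilon_{i,l},\varepsilon_{i,l}])$. This completes stage $l$.

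\emph{Step 4: The limit.} The three sequences of operators are Cauchy in complete metrics, which proves (1). Moreover, $\Psi_i\in\overline{\cU_{i,l+1}}\subset\cU_{i,l}$ for all $l\geqslant i$. Hence \eqref{eq:generate} holds with $A_i=\Psi_i$ for every $l$, which proves (2).

Let $f$ be as in (3), and let $c_l$ be its average over $[0,K_l]\subset Y_l$. Since $\int_Xf\phi_n=\int_{Y_l}f\,\Pi_l\phi_n$, the bound \eqref{eq:tail} gives
\[
\Big|\int f\phi_n-c_l\int\phi_n\Big|\leqslant2^{-l}\|f\|_\infty,\quad n\leqslant l.
\]
If $c$ is a limit point of the bounded sequence $(c_l)$, then $\int(f-c)\phi_n=0$ for all $n$. Thus $f=c$.
\end{proof}

\section{Isomorphism theorems}\label{sec:proofs}

From now on, the data are those of Proposition \ref{prop:construct}. Letting $l\to\infty$ in Lemma \ref{lem:absorb}(1), we see that each of the limits $\Psi_i$, $\Theta_i$, and $\Xi_i$ satisfies the intertwining relation of its pair for all $\bt\in\Gamma$. We first identify the suspension of the action $R$, and then pass to a single transformation.

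\subsection{Properties of the action}

\begin{lem}[Gaussian structure]\label{lem:gaussian}
The action $R_*$ is isomorphic to the Gaussian action of the representation $\bigoplus_i(I_{\ell^2}\otimes D_i)$. In particular, it is isomorphic to its infinite Cartesian power.
\end{lem}

\begin{proof}
Let $Z_i=W_i^{\Psi_i\otimes I}$, an isonormal process on $\ell^2\otimes H_i$. It is $\cF_{i-1}$-measurable and independent of $\cF_i$, so $Z_1,Z_2,\ldots$ are independent. By Proposition \ref{prop:construct}(2), they generate $\cF_0$.

Fix $\bt\in\Gamma$ and omit it from the notation. On $\cF_{i-1}$, the transformation $R_*$ acts as $(S_{i-1})_*$. By \eqref{eq:tower} and \eqref{eq:covariance},
\[
\wh{R_*}\,\W_i=\W_i\big(V(S_i)\otimes D_i\big).
\]
Tensoring the intertwining relation for $\Psi_i$ with $F(u_i)$ gives
\[
\big(V(S_i)\otimes D_i\big)(\Psi_i\otimes I)=(\Psi_i\otimes I)\big(\wh{(S_i)_*}\otimes I_{\ell^2}\otimes D_i\big).
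\]
Lemma \ref{lem:frame}(2) now yields $\wh{R_*}Z_i(h)=Z_i((I_{\ell^2}\otimes D_i)h)$. Thus $\sum_iZ_i(h_i)$ is a generating, equivariant isonormal process on the direct sum. The last claim holds because this representation is equivalent to the sum of countably many copies of itself.
\end{proof}

The separation of speeds between the levels allows us to randomize the first $i$ levels while hardly moving the others.

\begin{lem}[Weak limits]\label{lem:weak}
Fix $i\in\N$.
\begin{enumerate}[label=(\arabic*)]
\item As $l\to\infty$, we have $u_j(\bt_{i,l})\to0$ weakly for $j\leqslant i$, and $u_j(\bt_{i,l})e_j\to e_j$ for $j>i$.
\item As $l\to\infty$, we have $\wh R(\bt_{i,l})\to\Pi_i$ weakly on $L^2(X)$.
\end{enumerate}
Moreover, $\Pi_i\to0$ strongly as $i\to\infty$, and the action $R$ is ergodic.
\end{lem}

\begin{proof}
(1) Let $x,x'\in E_j$ be elementary tensors with all but finitely many entries equal to $e$. For large $l$,
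\[
\langle u_j(\bt_{i,l})x,x'\rangle=\langle x,x'\rangle\,\big\langle\lambda(2\varepsilon_{i,l})v_{\varepsilon_{j,l}},v_{\varepsilon_{j,l}}\big\rangle.
\]
If $j\leqslant i$, then $\varepsilon_{j,l}\leqslant\varepsilon_{i,l}\leqslant1/4$, and the last factor vanishes. If $j>i$, it equals $1-\varepsilon_{i,l}/\varepsilon_{j,l}\geqslant1-2^{-l}$. This proves (1).

(2) Let $M=M_1\times\cdots\times M_i$, $a\in L^\infty(M)$, and $b\in L^1(Y_i)\cap L^2(Y_i)$. By \eqref{eq:tower}, $\wh R(\bt_{i,l})(a\otimes b)=a_l\otimes b_l$, where $\|a_l\|_\infty=\|a\|_\infty$. By (1), $D_j(\bt_{i,l})\to0$ weakly for $j\leqslant i$, so $a_l\to\int a$ weakly in $L^2(M)$ by \eqref{eq:fock}. By Proposition \ref{prop:construct}(4), $b_l\to b$ in $L^1$ and in $L^2$. Therefore,
\begin{equation}\label{eq:weak}
\int_Xf\,\wh R(\bt_{i,l})(a\otimes b)\longrightarrow\int_Ma\cdot\int_Xf\,(1\otimes b)
\end{equation}
for every $f$ in $L^2(X)$ or in $L^\infty(X)$. The first case gives (2).

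If $f\in L^\infty(X)$ is $R$-invariant, then the left-hand side of \eqref{eq:weak} equals $\int f\,(a\otimes b)$. Hence $f$ is a function of the $Y_i$-coordinate. As $i$ is arbitrary, $f$ is constant by Proposition \ref{prop:construct}(3). Similarly, if $f\in\bigcap_iL^2(Y_i)$, then $\arctan f$ is constant, and so $f=0$. Thus the decreasing projections $\Pi_i$ tend to zero.
\end{proof}

\begin{lem}[Multiplicity one]\label{lem:cyclic}
In Case A, the action $R_*$ is isomorphic to the Gaussian action of $\bigoplus_iu_i$, and this representation has a cyclic vector.
\end{lem}

\begin{proof}
Write $g_i=G(u_i)$, so that $R_*\cong\prod_ig_i^\N$ by Lemma \ref{lem:gaussian}. We claim that
\begin{equation}\label{eq:reduce}
g_i^\N\times g_{i+1}\cong g_i\times g_{i+1}.
\end{equation}
On the space of the left-hand side, let $\cB$ be the $\sigma$-algebra of the factor $g_{i+1}$, and let $W$ be the isonormal process on $E_i\otimes\ell^2$ of the factor $g_i^\N$. The Koopman operators of the action transform the associated isometry $\W$ by $\wh g_{i+1}\otimes u_i\otimes I_{\ell^2}$. The operator $\Psi=(\Lambda_i\otimes I)\,\Xi_i$ is a frame from $L^2(\cB;E_i)$ to $L^2(\cB;E_i\otimes\ell^2)$. The intertwining relation of the third pair reads
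\[
(\wh g_{i+1}\otimes u_i\otimes I_{\ell^2})\,\Psi=\Psi\,(\wh g_{i+1}\otimes u_i).
\]
By Lemma \ref{lem:frame}, $W^\Psi$ generates a copy of $g_i$ that is independent of $\cB$, and the two together generate the whole $\sigma$-algebra. This proves \eqref{eq:reduce}.

Apply \eqref{eq:reduce} to all odd $i$, using one copy of $g_{i+1}$ out of $g_{i+1}^\N$. Then apply it to all even $i$, using the single remaining copy of $g_{i+1}$. We obtain
\[
\prod_ig_i^\N\;\cong\;\prod_{i\text{ odd}}g_i\times\prod_{i\text{ even}}g_i^\N\;\cong\;\prod_ig_i,
\]
and the last action is the Gaussian action of $\bigoplus_iu_i$.

Let $\cL$ be the closed span of the orbit of $\sum_j2^{-j}e_j$. As $\cL$ is weakly closed, Lemma \ref{lem:weak}(1) shows that it contains $\sum_{j>i}2^{-j}e_j$ for every $i$. Hence it contains every $e_i$. For irrational $\varepsilon$, no Fourier coefficient of $v_\varepsilon$ vanishes, so the translates of $v_\varepsilon$ span a dense subspace of $L^2(\T)$. The orbit of $e_i$ consists of tensor products of such translates, and therefore spans a dense subspace of $E_i$. Thus $\cL=\bigoplus_iE_i$.
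\end{proof}

\begin{lem}[Koopman representation]\label{lem:koopman}
In Case B, the action $R_*$ is isomorphic to the Gaussian action of $\wh R$.
\end{lem}

\begin{proof}
Let $L^2_0(M_i)$ be the space of centered functions in $L^2(M_i)$. Since $\Pi_i\to0$, we have the $\wh R$-invariant decomposition
\[
L^2(X)=\bigoplus_i\big(L^2(Y_{i-1})\ominus L^2(Y_i)\big)=\bigoplus_iL^2_0(M_i)\otimes L^2(Y_i).
\]
By Lemma \ref{lem:fock}, the representation on $L^2_0(M_i)$ is equivalent to $D_i$. Thus $\wh R$ is equivalent to $\bigoplus_i(\wh S_i\otimes D_i)$. The operator $\Theta_i\otimes I_{F_i}$ intertwines $I_{L^2(Y_i)}\otimes D_i$ with $\wh S_i\otimes D_i$. As $L^2(Y_i)\cong\ell^2$, the representation $\wh R$ is equivalent to the one in Lemma \ref{lem:gaussian}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:scalar}, \ref{thm:koopman}, and \ref{thm:many}}

In either case, let $\cA$ be the closure of $R(\Gamma)$ in $\Aut(X)$. We call $T\in\cA$ a \emph{generator} if $\{T^n:n\geqslant N\}$ is dense in $\cA$ for every $N$. Generators exist by Lemma \ref{lem:baire}.

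\begin{lem}[Generators]\label{lem:generator}
Every generator $T$ is ergodic and rigid. Its suspension $T_*$ is weakly mixing and has singular spectrum and zero entropy.
\end{lem}

\begin{proof}
Since $\id\in\cA$, the transformation $T$ is rigid. Let $f\in L^\infty(X)$ be $T$-invariant. For $\phi\in L^1(X)$, the continuous function $S\mapsto\int f\,\wh S\phi$ is constant on the powers of $T$, and hence on $\cA$. So $f$ is $R$-invariant, and it is constant by Lemma \ref{lem:weak}.

By the same lemma, $0$ lies in the weak closure of $\{\wh S:S\in\cA\}$. Hence $\wh T^{n_k}\to0$ weakly along some sequence, and $T_*$ is weakly mixing by \eqref{eq:fock}. Finally, $T_*$ is rigid. By the Riemann--Lebesgue lemma, its spectrum has no absolutely continuous part. Positive entropy would produce a Lebesgue component in the spectrum \cite{CFS1982}, so the entropy is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
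Let $T$ be a generator in Case A. By Lemma \ref{lem:cyclic}, there is a Gaussian Hilbert space $\mathcal Z\subset L^2(X^*)$ that generates $\cF_0$ and is the closed span of $\{\wh{R(\bt)_*}\,\xi:\bt\in\Gamma\}$ for some $\xi\in\mathcal Z$. The map $S\mapsto\wh{S_*}\xi$ is continuous, and both $R(\Gamma)$ and the powers of $T$ are dense in $\cA$. Therefore, $\mathcal Z$ is also the closed span of $\{\xi\circ T_*^n:n\in\Z\}$. So this sequence is stationary, centered, and Gaussian, and it generates $\cF_0$. In other words, $T_*\cong G_\sigma$, where $\sigma$ is the spectral measure of $\xi$. By Lemma \ref{lem:generator}, $\sigma$ is continuous and singular, and the remaining assertions hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:koopman}]
Let $T$ be a generator in Case B. By Lemma \ref{lem:koopman}, there is an isonormal process $Z$ on $L^2(X)$, defined on $X^*$ and generating $\cF_0$, such that
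\[
\wh{S_*}Z(f)=Z(\wh Sf),\quad f\in L^2(X),
\]
for all $S\in R(\Gamma)$. Both sides are continuous in $S$, so the identity extends to $S=T$. Thus $T_*\cong G(\wh T)$, and Lemma \ref{lem:generator} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Lemma \ref{lem:baire} also applies to $\cA\times\cA$, so its generators form a dense $G_\delta$ set. The group $\cA$ contains a non-trivial connected subgroup and therefore has no isolated points. By Mycielski's theorem \cite[Theorem 19.1]{Kec1995}, there is a Cantor set in $\cA$ any two distinct elements $T,T'$ of which form a generator of $\cA\times\cA$. Each of them is then a generator of $\cA$, so the preceding proofs apply to it.

For such a pair we can find $(n_k)$ with $T^{n_k}\to\id$ and $\wh{T'}^{\,n_k}\to0$ weakly. Let $\nu$ be a joining of $T_*$ and $T'_*$, and let $f,f'\in L^2(X^*)$. By invariance and \eqref{eq:fock},
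\[
\int f\otimes f'\,\ud\nu=\int\wh{T_*}^{\,n_k}f\otimes\wh{T'_*}^{\,n_k}f'\,\ud\nu\longrightarrow\E[f]\,\E[f'].
\]
Hence $\nu$ is the product measure.
\end{proof}

\appendix

\section{Generators of a limit of tori}

The following is a standard application of the Baire category theorem.

\begin{lem}[Generic generators]\label{lem:baire}
Let $\cA$ be a Polish group containing an increasing sequence of continuous homomorphic images of finite-dimensional tori with dense union. The elements $T$ such that $\{T^n:n\geqslant N\}$ is dense for every $N$ form a dense $G_\delta$ subset of $\cA$.
\end{lem}

\begin{proof}
It suffices to show that, for non-empty open $\cU\subset\cA$ and $N\in\N$, the open set $\{T:T^n\in\cU\text{ for some }n\geqslant N\}$ is dense. Let $\cU'$ be non-empty and open. One of the given subgroups, say $\pi(\T^l)$, meets both $\cU$ and $\cU'$. The open set $\pi^{-1}(\cU')$ contains a point $\theta$ whose coordinates, together with $1$, are rationally independent. By Kronecker's theorem, $n\theta\in\pi^{-1}(\cU)$ for some $n\geqslant N$. Thus $T=\pi(\theta)\in\cU'$ is as required.
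\end{proof}

\section{A representation equivalent to its reduced Fock space}

\begin{lem}[Fock space]\label{lem:fock}
Let $E$ be a Hilbert space and $H=\ell^2\otimes\bigoplus_{k\geqslant1}E^{\otimes k}$. As orthogonal representations of $O(E)$, the spaces $L^2_0(\Omega_H)$ and $H$ are equivalent.
\end{lem}

\begin{proof}
The representation $H$ is equivalent to the sum $H^{\oplus\N}$ of countably many copies of itself, and it contains a copy of each $H^{\otimes k}$, $k\geqslant1$. The chaos decomposition gives $L^2_0(\Omega_H)\cong H\oplus A$, where $A$ is the sum of the symmetric tensor powers of $H$ of order at least two. Hence $A$ embeds in $H$, say $H\cong A\oplus B$. It follows that
\[
H\cong H^{\oplus\N}\cong A^{\oplus\N}\oplus B^{\oplus\N}\cong A\oplus H\cong L^2_0(\Omega_H).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1970}
D.~V. Anosov and A.~B. Katok (1970):
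New examples in smooth ergodic theory. Ergodic diffeomorphisms.
{\em Trans. Moscow Math. Soc.} {\bf 23}, 1--35.

\bibitem{BHV2008}
B.~Bekka, P.~de~la Harpe, and A.~Valette (2008):
{\em Kazhdan's property (T)}.
Cambridge University Press, Cambridge.

\bibitem{CFS1982}
I.~P. Cornfeld, S.~V. Fomin, and Ya.~G. Sinai (1982):
{\em Ergodic theory}.
Springer, New York.

\bibitem{DFLP2008}
Y.~Derriennic, K.~Fr\k{a}czek, M.~Lema\'nczyk, and F.~Parreau (2008):
Ergodic automorphisms whose weak closure of off-diagonal measures consists of ergodic self-joinings.
{\em Colloq. Math.} {\bf 110}, 81--115.

\bibitem{Fell1962}
J.~M.~G. Fell (1962):
Weak containment and induced representations of groups.
{\em Canad. J. Math.} {\bf 14}, 237--268.

\bibitem{Hill1971}
D.~G.~B. Hill (1971):
$\sigma$-finite invariant measures on infinite product spaces.
{\em Trans. Amer. Math. Soc.} {\bf 153}, 347--370.

\bibitem{Ito1956}
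K.~It\^o (1956):
Spectral type of the shift transformation of differential processes with stationary increments.
{\em Trans. Amer. Math. Soc.} {\bf 81}, 253--263.

\bibitem{Jan1997}
S.~Janson (1997):
{\em Gaussian Hilbert spaces}.
Cambridge University Press, Cambridge.

\bibitem{JRR2017}
\'E.~Janvresse, E.~Roy, and T.~de~la Rue (2017):
Poisson suspensions and SuShis.
{\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 50}, 1301--1334.

\bibitem{Kec1995}
A.~S. Kechris (1995):
{\em Classical descriptive set theory}.
Springer, New York.

\bibitem{LP2017}
G.~Last and M.~Penrose (2017):
{\em Lectures on the Poisson process}.
Cambridge University Press, Cambridge.

\bibitem{LPT2000}
M.~Lema\'nczyk, F.~Parreau, and J.-P. Thouvenot (2000):
Gaussian automorphisms whose ergodic self-joinings are Gaussian.
{\em Fund. Math.} {\bf 164}, 253--293.

\bibitem{Mar1970}
G.~Maruyama (1970):
Infinitely divisible processes.
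{\em Theory Probab. Appl.} {\bf 15}, 1--22.

\bibitem{Orn1970}
D.~Ornstein (1970):
Two Bernoulli shifts with infinite entropy are isomorphic.
{\em Adv. Math.} {\bf 5}, 339--348.

\bibitem{PR2015}
F.~Parreau and E.~Roy (2015):
Prime Poisson suspensions.
{\em Ergodic Theory Dynam. Systems} {\bf 35}, 2216--2230.

\bibitem{Roy2007}
E.~Roy (2007):
Ergodic properties of Poissonian ID processes.
{\em Ann. Probab.} {\bf 35}, 551--576.

\bibitem{Roy2009}
E.~Roy (2009):
Poisson suspensions and infinite ergodic theory.
{\em Ergodic Theory Dynam. Systems} {\bf 29}, 667--683.

\end{thebibliography}

\end{document}
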